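\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\adj}{\operatorname{adj}}

\title[Spectra of bounded integer matrices]{The number of characteristic polynomials and eigenvalues of bounded integer matrices}
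\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 15B36; Secondary 15A18, 11C20, 15B52, 05A16}
\keywords{characteristic polynomial, integer matrix, sign matrix, entropy, integral spectrum}

\begin{document}

\begin{abstract}
Let $S$ be a fixed finite set of at least two integers. We prove that the $n\times n$ matrices with entries in $S$ have
\[
        |S|^{(1-o(1))n^2}
\]
distinct characteristic polynomials, and that the same formula counts their distinct eigenvalues. It also holds for $S=\{-h,\ldots,h\}$ whenever $h=n^{o(1)}$. In this range it answers, on the logarithmic scale, two questions of Abrams, Landau, Pommersheim and Srivastava. The proof attaches a border of $o(n)$ rows and columns that writes linear measurements of a matrix into the digits of the coefficients of its characteristic polynomial. An entropy argument prevents the nonlinear terms from erasing them. We also show that a single polynomial with integer roots is shared by at least $2^{n^2/2}$ sign matrices for large $n$. This disproves Vu's Gaussian integral spectrum conjecture.
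\end{abstract}
\maketitle

\section{Introduction}

For a finite set $S\subset\Z$, let
\[
        \cP_n(S):=\{\det(zI-M):M\in S^{n\times n}\},
\]
and let $\cE_n(S)$ be the set of complex roots of these polynomials. Counting the matrices gives
\begin{equation}\label{eq:trivial}
        |\cP_n(S)|\leq |S|^{n^2},\qquad |\cE_n(S)|\leq n|S|^{n^2}.
\end{equation}
Abrams, Landau, Pommersheim and Srivastava asked how large these two sets are for integer matrices of height $h$, that is, for $S=\{-h,\ldots,h\}$ \cite[Section~6]{ALPS}. Their lower bounds, later improved by M\'erai and Shparlinski \cite{MS}, have the form $h^{(1/4+o(1))n^2}$. We show that when the dimension is large compared with the height, the exponent in \eqref{eq:trivial} is the correct one.

\begin{theorem}\label{thm:main}
For every positive integer $d$ there are constants $K,\eps_0>0$ with the following property. Let $n\geq2$, let $S\subseteq\{-h,\ldots,h\}$ contain two integers that differ by $d$, and suppose that
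\[
        \eps:=\sqrt{\frac{\log(2h+1)}{\log n}}\leq\eps_0 .
\]
Then
\[
        \min\bigl\{|\cP_n(S)|,\,|\cE_n(S)|\bigr\}\geq |S|^{(1-K\eps\log(1/\eps))n^2}.
\]
In particular, both sets have size $|S|^{(1-o(1))n^2}$ if $S$ is fixed and $|S|\geq2$, and also if $S=\{-h,\ldots,h\}$ with $1\leq h=n^{o(1)}$.
\end{theorem}

Thus sign matrices have $2^{(1-o(1))n^2}$ spectra, and so do $0$-$1$ matrices. Some restriction on $h$ is needed: the conclusion is false once $h$ exceeds $\sqrt n$ by a fixed power of $n$ (Remark~\ref{rem:large-h}).

By Theorem~\ref{thm:main}, a class of cospectral sign matrices has only $2^{o(n^2)}$ members on average. Vu conjectured that the sign matrices whose eigenvalues are all Gaussian integers also number $2^{o(n^2)}$, or equivalently that this event has probability $2^{-(1+o(1))n^2}$ \cite[Section~9]{Vu}. A short separate argument shows that this is false.

\begin{theorem}\label{thm:integral}
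Let $M_n$ be uniformly distributed on $\{\pm1\}^{n\times n}$. With probability at least
\[
        12^{-n}\sqrt{(n-1)!}\;2^{-\binom n2},
\]
its characteristic polynomial is $z^n$ if $n$ is even, and $z^{n-1}(z-1)$ if $n$ is odd.
\end{theorem}

For large $n$, a random sign matrix is therefore more likely to have only integer eigenvalues than to be symmetric.

\subsection{Context}
Most work on characteristic polynomials of integer matrices fixes $n$ and lets $h$ grow. The matrices with a given polynomial are counted in \cite{HOS,BGS}, and \cite{HOS} also raises the problem of counting the polynomials. In that regime the sizes of the coefficients leave room for only $O_n(h^{n(n+1)/2})$ polynomials. For bounded entries, on the other hand, the spectrum is expected to identify the matrix up to obvious symmetries. Vu's finger print conjecture asserts this for almost all sign matrices \cite[Conjecture~11.2]{Vu}, and Xiang has proved that almost every graph is determined by its spectrum together with that of its complement \cite{Xiang}. Theorem~\ref{thm:main} establishes the exponent predicted by the finger print conjecture, although it does not prove that conjecture.

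The symmetric counterpart of the question in Theorem~\ref{thm:integral} was studied by Ahmadi, Alon, Blake and Shparlinski \cite{AABS} and by Costello and Williams \cite{CW}. Our examples are not symmetric, and they have no bearing on Vu's conjecture for that model.

\subsection{Proof overview}
We start from a matrix $X\in S^{m\times m}$, with $m=(1-o(1))n$, and add a border. Section~\ref{sec:border} shows that, at the price of a constant factor in the width of the border, we may design it with zeros and signs, even if $S$ has neither.

Coin-weighing matrices give $V$ with $O(\eps n)$ rows and $U$ with $O(\eps n)$ columns such that $VXU$ determines $X$, even modulo a prime $q=o(n)$. The border places these measurements in the reversed characteristic polynomial. Apart from scaling factors and a small enlargement of $X$, this polynomial takes the form
\[
        \det(I-wX)\Bigl(1-\sum_{j,l=0}^{q}q^lw^{j+2l+3}\,C_j(I-wX)^{-1}B_l\Bigr),
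\]
where the rows $C_j$ and columns $B_l$ are ours to choose. A conference matrix supplies all the weights $1,q,\ldots,q^q$ using only $O(q)$ indices. This is why the border can be thin.

The measurement $C_jXB_l$ appears in the $l$th base-$q$ digit of one coefficient, where it is added to terms of high degree in $X$. We never compute those terms. If $F$ and $G$ are functions of a random $X$, then $F$ or $F+G$ has at least half the entropy of $G$. At each position we can therefore switch a measurement on or off so as to gain half of what it would have revealed. This is the simplest form of the idea behind randomness mergers \cite{TaShma,DW}. We use it first along the powers of $w$, to choose the $C_j$, and then along the powers of $q$, to choose the $B_l$.

To count eigenvalues, we need one root to identify almost the whole polynomial. For this we first complete $X$ to a matrix that is nilpotent modulo a fixed prime $p$, and then apply a variant of Eisenstein's criterion.

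\section{Parameters and bordered matrices}\label{sec:border}

Until Section~\ref{sec:integral} we assume the hypotheses of Theorem~\ref{thm:main}. Logarithms are natural, implied constants depend only on $d$, and $\eps_0$ is sufficiently small in terms of $d$. Since $2h+1=n^{\eps^2}\geq3$, we have
\[
        \eps\geq(\log n)^{-1/2},\qquad n^{\eps}\geq e^{1/\eps}.
\]
In particular, $n$ and $n^\eps$ are as large as we wish.

Fix $a$ with $a,a+d\in S$. Put $c=2d$ and $\sigma=2a+d$, and let $p$ be the least prime that does not divide $c$. By Bertrand's postulate there is a prime $q$ with
\[
        144\,\eps n\log(1/\eps)\leq q\leq 288\,\eps n\log(1/\eps).
\]
Set
\[
        r=\lfloor72\eps n\rfloor,\qquad g=p\lceil n^{2/3}\rceil,\qquad
        k=g+3(q+1),\qquad m=n-16pk.
\]
Then
\begin{equation}\label{eq:parameters}
        n^{2/3}<q<n,\qquad q\nmid pc,\qquad e^{-q/(2r)}\leq\eps,\qquad
        m=\bigl(1-O(\eps\log(1/\eps))\bigr)n .
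\end{equation}
We write $\one$ for an all-ones column and $J$ for an all-ones matrix of any shape.

\begin{lemma}\label{lem:realize}
Let $X\in S^{m\times m}$, and let $P,Q,Z$ be integer matrices of sizes $m\times k$, $k\times m$ and $k\times k$. Suppose that the entries of $Q$ lie in $\{0,\pm1\}$, and that those of $P$ and $Z$ have absolute value at most $p$. Put
\[
        A=\begin{pmatrix}
        X&cP&4pk\sigma\one\\
        cQ&cZ&0\\
        \sigma\one^T&0&8pk\sigma
        \end{pmatrix}.
\]
Then there is $M\in S^{n\times n}$ with $\det(I-wM)=\det(I-wA)$.
\end{lemma}

\begin{proof}
We first split each of the $k$ middle indices into $4p$ copies, as in the state splitting of symbolic dynamics \cite{Williams}. Write $4P=\sum_{i=1}^{4p}P_i$ and $Z=\sum_{i=1}^{4p}Z_i$, where the summands have entries in $\{0,\pm1\}$. Let $E$ be the $4pk\times k$ matrix made by stacking $4p$ identity matrices, and put
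\[
        \hat P=(P_1,\ldots,P_{4p}),\qquad \hat Q=EQ,\qquad \hat Z=E(Z_1,\ldots,Z_{4p}).
\]
These matrices have entries in $\{0,\pm1\}$, and $\hat PE=4P$, $\hat ZE=EZ$.

Next we replace each copy by four indices. Choose $\alpha,\beta,\gamma\in\{\pm1\}^4$ so that $\one,\alpha,\beta,\gamma$ are mutually orthogonal. For a matrix $T$, let $T^\circ$ have entry $1$ where $T$ vanishes and entry $0$ elsewhere. Define a block matrix $M$ on $\R^m\oplus(\R^{4pk}\otimes\R^4)$ by $M_{11}=X$ and
\begin{align*}
        2M_{12}&=\sigma J+d\,(\hat P\otimes\alpha^T+\hat P^\circ\otimes\gamma^T),\\
        2M_{21}&=\sigma J+d\,(\hat Q\otimes\alpha+\hat Q^\circ\otimes\beta),\\
        2M_{22}&=\sigma J+d\,(\hat Z\otimes\alpha\alpha^T+\hat Z^\circ\otimes\beta\gamma^T).
\end{align*}
Its order is $m+16pk=n$. Every entry outside $X$ equals $(\sigma\pm d)/2$, and hence lies in $S$.

In the second summand consider the vectors $\omega=\frac12\one$ and $f_v=\frac14Ee_v\otimes\alpha$, for $1\leq v\leq k$, and the subspace $\mathcal K=\R^{4pk}\otimes\beta$. The matrix $M$ annihilates $\mathcal K$, and its image lies in
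\[
        \mathcal V=\R^m\oplus\operatorname{span}(f_1,\ldots,f_k,\omega)\oplus\mathcal K .
\]
Hence $\det(I-wM)$ can be computed on $\mathcal V/\mathcal K$. Modulo $\mathcal K$ we have
\begin{align*}
        Me_i&=Xe_i+c\sum_vQ_{vi}f_v+\sigma\omega\qquad(1\leq i\leq m),\\
        Mf_v&=cPe_v+c\sum_uZ_{uv}f_u,\\
        M\omega&=4pk\sigma(e_1+\cdots+e_m)+8pk\sigma\omega .
\end{align*}
So the induced map has matrix $A$.
\end{proof}

\section{Nilpotent completions modulo $p$}\label{sec:nilpotent}

The first $g$ indices of the border will turn $X$ into a single nilpotent Jordan block modulo $p$. Put $\ell=m+g$. The second half of the next proof is the classical pole-placement argument of control theory; compare Wimmer \cite{Wimmer}.

\begin{lemma}\label{lem:completion}
At least half of the matrices $X\in S^{m\times m}$ have an $\ell\times\ell$ integer completion
\[
        Y=\begin{pmatrix}X&cP_0\\ cQ_0&cZ_0\end{pmatrix}
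        \qquad\text{with}\qquad
        Y^{\ell}\equiv0,\quad Y^{\ell-1}\not\equiv0\pmod p,
\]
where $Q_0$ has entries in $\{0,1\}$ and $P_0,Z_0$ have entries in $\{0,\ldots,p-1\}$.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $S^{m\times m}$, and put $t=\lceil n^{2/3}\rceil$. Since $a\not\equiv a+d\pmod p$, an entry of $X$ has any given residue with probability at most $1-1/|S|$. Fix $\lambda\in\overline\F_p$. If $X-\lambda I$ has corank at least $t$, choose a nonsingular submatrix of maximal order. There are at most $4^m$ possible positions for it. The complementary block has at least $t^2$ entries, and their residues are determined by the other entries of $X$. An eigenvalue has degree at most $m$ over $\F_p$, so at most $p^{m+1}$ values of $\lambda$ need be considered. As $|S|\leq n^{1/4}$, the probability that some eigenspace has dimension at least $t$ is at most
\[
        p^{m+1}4^me^{-t^2/|S|}\leq\tfrac12 .
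\]

Fix $X$ outside this event. Modulo $p$ it has at most $t$ nonconstant invariant factors, so the row vectors form an $\F_p[X]$-module with $t$ generators. Each generator is a linear combination of $p$ vectors with entries in $\{0,1\}$. Take these $g=pt$ vectors as the rows of $Q_0$. The rows of the matrices $Q_0X^i$ then span $\F_p^m$, so $\ker Q_0$ contains no nonzero $X$-invariant subspace.

Let $L_0=\F_p^\ell$ and $L_1=\F_p^m\oplus0$. Define $\varphi:L_1\to L_0$ by $\varphi(x,0)=(Xx,cQ_0x)$, and put
\[
        L_{i+1}=\{v\in L_1:\varphi v\in L_i\}\qquad(i\geq1).
\]
These subspaces decrease. Their limit is invariant under $\varphi$, and hence is zero. Moreover, $\varphi$ induces injections $L_{i+1}/L_{i+2}\to L_i/L_{i+1}$ for all $i\geq0$. Starting from the last nonzero $L_i$, choose representatives of a basis of each quotient, always including the images of the vectors chosen at the preceding step. The result is a basis of $L_0$ made of $g$ chains $v,\varphi v,\ldots,\varphi^iv$, such that removing the last vector of every chain leaves a basis of $L_1$.

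Extend $\varphi$ to $L_0$ by sending the last vector of each chain to the first vector of the next, and the last vector of the final chain to zero. The extension is a single nilpotent Jordan block. Its first $m$ columns are the prescribed ones. Since $p\nmid c$, its last $g$ columns can be lifted to the required form.
\end{proof}

Fix one completion $Y=Y(X)$ for each such $X$. By the pigeonhole principle there are indices $i_0,j_0$ and a set $\cX$ of these matrices such that
\begin{equation}\label{eq:family}
        |\cX|\geq\frac{|S|^{m^2}}{2n^2},\qquad
        (Y^{\ell-1})_{i_0j_0}\not\equiv0\pmod p\quad\text{for all }X\in\cX .
\end{equation}
We also adjoin the last row and column required by Lemma~\ref{lem:realize}, and write
\[
        Y_+=\begin{pmatrix}
        X&cP_0&4pk\sigma\one\\
        cQ_0&cZ_0&0\\
        \sigma\one^T&0&8pk\sigma
        \end{pmatrix}.
\]
This matrix has order $\ell+1$, and its last column vanishes modulo $p$.

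\section{Linear measurements and entropy}

We begin with the random coin-weighing construction of Erd\H os and R\'enyi \cite{ER}, in a form that allows integer weights.

\begin{lemma}\label{lem:weighing}
Let $s$ be a sufficiently large integer, and let $b\geq1$ be an integer. There is a sign matrix with $s$ columns and at most $9s\log(2b+1)/\log s$ rows whose kernel contains no nonzero vector of $\{-b,\ldots,b\}^s$.
\end{lemma}

\begin{proof}
Take $t=\lceil8s\log(2b+1)/\log s\rceil$ independent uniform sign rows. By Erd\H os's form of the Littlewood--Offord inequality \cite{Erdos}, a fixed vector with $u\geq1$ nonzero entries is orthogonal to one row with probability at most $\min(1/2,u^{-1/2})$. Separating $u\leq\sqrt s$ from $u>\sqrt s$, the expected number of forbidden kernel vectors is at most
\[
        \bigl(s(2b+1)\bigr)^{\sqrt s}\,2^{-t}+(2b+1)^ss^{-t/4}.
\]
The second term is at most $3^{-s}$. The first tends to zero as $s\to\infty$, uniformly in $b$.
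\end{proof}

\begin{corollary}\label{cor:tests}
There are $V\in\{0,\pm1\}^{r\times m}$ and $U\in\{0,\pm1\}^{m\times r}$ such that the map $X\mapsto VXU\bmod q$ is injective on $S^{m\times m}$.
\end{corollary}

\begin{proof}
For $s\leq n$, take the direct sum of $\lceil m/s\rceil$ copies of the matrix in Lemma~\ref{lem:weighing}, and keep its first $m$ columns. This matrix has at most $18n\log(2b+1)/\log s$ rows, each with at most $s$ nonzero entries. It annihilates no nonzero vector of $\{-b,\ldots,b\}^m$.

Let $U^T$ be this matrix for $s_1=\lceil n^\eps\rceil$ and $b_1=2h$, and let $V$ be this matrix for $s_2=\lceil\sqrt n\rceil$ and $b_2=2hs_1$. We have $2b_1+1\leq n^{2\eps^2}$ and $2b_2+1\leq n^{2\eps}$. The numbers of rows are therefore at most $36\eps n$ and $72\eps n$, and we add zero rows to make both equal to $r$.

Let $D$ be the difference of two distinct matrices in $S^{m\times m}$. Then $DU$ is nonzero and has entries of absolute value at most $b_2$. Hence $VDU$ is nonzero and has entries of absolute value at most $2hs_1s_2<n^{2/3}<q$.
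\end{proof}

We write $\HH$ for Shannon entropy. The next lemma lets us combine measurements in the presence of arbitrary unwanted terms.

\begin{lemma}\label{lem:merge}
Let $X$ be a random variable with finitely many values, and let $\Gamma_0\supseteq\Gamma_1\supseteq\cdots\supseteq\Gamma_q$ be abelian groups. Let $F_0$ be a function of $X$ with values in $\Gamma_0$. For $0\leq j<q$, let $G_{j,1},\ldots,G_{j,r}$ be functions of $X$ with values in $\Gamma_j$, and suppose that
\[
        \HH\bigl(X\bigm|G_{j,1},\ldots,G_{j,r}\bmod\Gamma_{j+1}\bigr)\leq\eta .
\]
Then one can choose functions $G_j\in\{0,G_{j,1},\ldots,G_{j,r}\}$, the choices not depending on the value of $X$, so that
\[
        \HH(X\mid F_0+G_0+\cdots+G_{q-1})\leq\eta+e^{-q/(2r)}\HH(X).
\]
\end{lemma}

\begin{proof}
Suppose that $G_0,\ldots,G_{j-1}$ have been chosen. Put
\[
        F_j=F_0+G_0+\cdots+G_{j-1},\qquad \Phi_j=F_j\bmod\Gamma_j,\qquad \delta_j=\HH(X\mid\Phi_j).
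\]
Let a bar denote reduction modulo $\Gamma_{j+1}$. Subadditivity gives
\[
        \delta_j\leq\eta+\sum_{i=1}^r\HH(\overline G_{j,i}\mid\Phi_j),
\]
so $\HH(\overline G_{j,i}\mid\Phi_j)\geq(\delta_j-\eta)/r$ for some $i$. The pair $(\overline F_j,\overline F_j+\overline G_{j,i})$ determines $\overline G_{j,i}$. Hence one of the choices $G_j=0$ and $G_j=G_{j,i}$ gives
\[
        \HH(\Phi_{j+1}\mid\Phi_j)\geq\frac{\delta_j-\eta}{2r}.
\]
The variable $\Phi_{j+1}$ is a function of $X$. It determines $\Phi_j$, because $G_j$ takes values in $\Gamma_j$. Thus $\delta_{j+1}=\delta_j-\HH(\Phi_{j+1}\mid\Phi_j)$, and
\[
        \delta_{j+1}-\eta\leq\Bigl(1-\frac1{2r}\Bigr)(\delta_j-\eta).
\]
Iterating from $\delta_0=\HH(X)$ proves the lemma, since $F_q$ determines $\Phi_q$.
\end{proof}

\section{Encoding a matrix in a characteristic polynomial}\label{sec:encoding}

We now use the remaining $3(q+1)$ indices of the border.

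\begin{proposition}\label{prop:encoding}
Put $\nu=\ell+3q+3$. One can assign to every $X\in\cX$ a monic polynomial $f_X\in\Z[z]$ of degree $\nu$ so that the following hold.
\begin{enumerate}
\item[(i)] The polynomial $z^{n-\nu}f_X(z)$ belongs to $\cP_n(S)$.
\item[(ii)] If $X$ is uniform on $\cX$, then $\HH(X\mid f_X)\leq2\eps\HH(X)+n\log q$.
\item[(iii)] Each $f_X$ has an irreducible factor over $\mathbb Q$ of degree at least $\nu-1$.
\end{enumerate}
\end{proposition}

The three parts are proved in the next three subsections.

\subsection{The border and its determinant}

By Paley's construction \cite{Paley}, there is a matrix $W$ of order $q+1$ with entries in $\{0,\pm1\}$ and
\[
        W^TW=qI .
\]
Index the standard basis of $\Z^{q+1}$ by $0,\ldots,q$, and let $N$ be the shift given by $Ne_l=e_{l+1}$ for $l<q$ and $Ne_q=0$.

Let $B$ have columns $B_0,\ldots,B_q$, and let $C$ have rows $C_0,\ldots,C_q$. All these vectors are to have length $\ell+1$, entries in $\{0,\pm1\}$, and last entry zero. We take $B_q$ to be the $j_0$th coordinate vector and $C_q$ to be the $i_0$th coordinate vector, with $i_0,j_0$ as in \eqref{eq:family}. The others are chosen in the next subsection. Define
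\[
        A=\begin{pmatrix}
        Y_+&cB&0&0\\
        0&0&cW^T&cp\,e_0e_0^T\\
        0&cWN&0&0\\
        cC&0&0&cN^T
        \end{pmatrix},
\]
and put
\[
        F_X(w)=\det(I-wA),\qquad \Delta=\det(I-wY_+),\qquad R=(I-wY_+)^{-1}.
\]
We regard $R$ as a matrix over $\Z[[w]]$.

\begin{lemma}\label{lem:determinant}
With this notation,
\begin{equation}\label{eq:determinant}
        F_X(w)=\Delta-p\sum_{j,l=0}^{q}q^l(cw)^{j+2l+3}\,\Delta\,C_jRB_l .
\end{equation}
\end{lemma}

\begin{proof}
Let $A'$ be $A$ with the block $cp\,e_0e_0^T$ replaced by zero. After reordering, $A'$ is block triangular with diagonal blocks
\[
        \begin{pmatrix}0&cW^T\\ cWN&0\end{pmatrix},\qquad Y_+,\qquad cN^T .
\]
The square of the first block is $qc^2(N\oplus WNW^{-1})$. So the first and third blocks are nilpotent, and $\det(I-wA')=\Delta$.

Let $x=(x_1,x_2,x_3,x_4)$ solve $(I-wA')x=(0,e_0,0,0)$. The two middle equations give $x_2=e_0+q(cw)^2Nx_2$. Consequently
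\[
        x_2=\sum_{l=0}^qq^l(cw)^{2l}e_l,\qquad
        x_1=cw\,RBx_2,\qquad
        e_0^Tx_4=\sum_{j=0}^q(cw)^{j+1}C_jx_1 .
\]
The determinant formula for a rank-one perturbation gives $F_X=\Delta\,(1-cpw\,e_0^Tx_4)$, which is \eqref{eq:determinant}.
\end{proof}

The entries of $\Delta R=\adj(I-wY_+)$ have degree at most $\ell$, and $\deg\Delta\leq\ell+1$. Thus $\deg F_X\leq\nu$, and we define
\[
        f_X(z)=z^\nu F_X(1/z).
\]
This polynomial is monic of degree $\nu$ because $F_X(0)=1$.

Move the last index of $Y_+$ to the end of $A$. Then $A$ has the form in Lemma~\ref{lem:realize}, with $k=g+3(q+1)$ middle indices. Indeed, the entries of $Q$ come from $Q_0$ and $C$, while those of $P$ and $Z$ have absolute value at most $p$. So $F_X=\det(I-wM)$ for some $M\in S^{n\times n}$. As $\nu=m+k\leq n$, this proves (i).

\subsection{Choosing the measurements}

Let $X$ be uniform on $\cX$. Let $V_1,\ldots,V_r$ be the rows of $V$ and $U_1,\ldots,U_r$ the columns of $U$ from Corollary~\ref{cor:tests}. Extend all of them by zeros to length $\ell+1$. Then $VY_+U$ is the original product $VXU$.

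We first choose the rows of $C$. Consider the row vector
\[
        T=\sum_{j=0}^q(cw)^jC_jY_+RU\bmod q\ \in\ \F_q[[w]]^r .
\]
Apply Lemma~\ref{lem:merge} with $\Gamma_j=w^j\F_q[[w]]^r$, with the term $j=q$ as $F_0$, and with
\[
        G_{j,i}=(cw)^jV_iY_+RU\bmod q .
\]
Since $R\equiv I\pmod w$, the class of $G_{j,i}$ modulo $\Gamma_{j+1}$ is $(cw)^j$ times the $i$th row of $VXU$. As $q\nmid c$, these $r$ classes determine $X$, so we may take $\eta=0$. By \eqref{eq:parameters}, we obtain fixed rows $C_0,\ldots,C_{q-1}\in\{0,V_1,\ldots,V_r\}$ for which
\begin{equation}\label{eq:first-stage}
        \HH(X\mid T)\leq\eps\HH(X).
\end{equation}

Now we choose the columns of $B$. Put
\[
        \Theta=(\Theta_1,\ldots,\Theta_r)=\sum_{j=0}^q(cw)^jC_jRU .
\]
The identity $R=I+wY_+R$ gives
\[
        \Theta\equiv\sum_{j=0}^q(cw)^jC_jU+wT\pmod q .
\]
The sum on the right does not depend on $X$, so $\Theta\bmod q$ determines $T$. Apply Lemma~\ref{lem:merge} again, this time with $\Gamma_l=q^l\Z[[w]]$ and
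\[
        G_{l,i}=-p\,q^l(cw)^{2l+3}\Delta\,\Theta_i .
\]
For $F_0$ take $\Delta$ together with the terms of \eqref{eq:determinant} that have $l=q$. The choice $G_l=G_{l,i}$ corresponds to $B_l=U_i$, and the choice $G_l=0$ to $B_l=0$. With this correspondence, the final sum in the lemma is $F_X$.

Since $q\nmid pc$, the classes of $G_{l,1},\ldots,G_{l,r}$ modulo $\Gamma_{l+1}$ determine $\Delta\Theta\bmod q$. The polynomial $\Delta\bmod q$ has constant term $1$, so it is invertible in $\F_q[[w]]$, and it takes at most $q^{\ell+1}\leq q^n$ values. Once its value is also given, we know $\Theta\bmod q$ and hence $T$. By \eqref{eq:first-stage}, the hypothesis of the lemma holds with
\[
        \eta=\eps\HH(X)+n\log q .
\]
We obtain fixed columns $B_0,\ldots,B_{q-1}$ with $\HH(X\mid F_X)\leq2\eps\HH(X)+n\log q$. This proves (ii).

\subsection{A large irreducible factor}

Modulo $p$, the last column of $Y_+$ vanishes and $Y^\ell=0$. Hence $\Delta\equiv1\pmod p$. Since $B_l$ and $C_j$ have last entry zero, we also have
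\[
        \Delta\,C_jRB_l\equiv\sum_{i=0}^{\ell-1}w^iC_jY^iB_l\pmod p,
\]
where that last entry is omitted on the right.

It follows from \eqref{eq:determinant} that $f_X\equiv z^\nu\pmod p$. Consider the coefficient of $z$ in $f_X$, which is the coefficient of $w^{\nu-1}$ in $F_X$. The first term of \eqref{eq:determinant} does not contribute, since $\deg\Delta<\nu-1$. Modulo $p^2$, the only contribution from the sum comes from $j=l=q$ and $i=\ell-1$. The coefficient is therefore congruent to
\[
        -p\,q^qc^{3q+3}(Y^{\ell-1})_{i_0j_0}\pmod{p^2}.
\]
By \eqref{eq:family}, it is not divisible by $p^2$.

Suppose that $f_X=uv$ with $u,v\in\Z[z]$ monic and both of degree at least $2$. Both reduce to powers of $z$ modulo $p$, so their constant and linear coefficients are multiples of $p$. The coefficient of $z$ in $uv$ is then a multiple of $p^2$, a contradiction. Since $\nu\geq4$, it follows that $f_X$ is either irreducible or the product of a linear polynomial and an irreducible one. This proves (iii) and completes the proof of Proposition~\ref{prop:encoding}.\qed

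\section{Proof of the main theorem}

Let $\mathcal F=\{f_X:X\in\cX\}$, and let $X$ be uniform on $\cX$. By Proposition~\ref{prop:encoding}(ii),
\[
        \log|\mathcal F|\geq\HH(f_X)=\HH(X)-\HH(X\mid f_X)\geq(1-2\eps)\log|\cX|-n\log q .
\]
Using \eqref{eq:parameters}, \eqref{eq:family} and $\eps\geq(\log n)^{-1/2}$, we get
\begin{equation}\label{eq:count}
        \log|\mathcal F|\geq\bigl(1-O(\eps\log(1/\eps))\bigr)n^2\log|S| .
\end{equation}
Part (i) gives $|\cP_n(S)|\geq|\mathcal F|$, which is the first bound.

By part (iii), a polynomial in $\mathcal F$ is determined by its monic irreducible factor of degree at least $\nu-1$, together with its integer root if it has one. By part (i), that root has absolute value at most $hn$. So at least $|\mathcal F|/(2hn+2)$ different irreducible factors occur. They have pairwise disjoint sets of roots, all contained in $\cE_n(S)$. Hence
\[
        |\cE_n(S)|\geq\frac{|\mathcal F|}{2hn+2},
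\]
and the denominator is absorbed by the error term in \eqref{eq:count}. The last assertion of Theorem~\ref{thm:main} follows from \eqref{eq:trivial}, since $\eps\to0$ in both cases and $d=1$ is admissible for an interval.\qed

\begin{remark}\label{rem:large-h}
By Hadamard's inequality, the coefficient of $z^{n-j}$ in the characteristic polynomial of a matrix of height $h$ has absolute value at most $2^n(h\sqrt n)^j$. Thus
\[
        |\cP_n(\{-h,\ldots,h\})|\leq2^{O(n^2)}(h\sqrt n)^{n(n+1)/2}.
\]
If $h\geq n^{1/2+\theta}$ for a fixed $\theta>0$, this is at most $(2h+1)^{(1-\kappa)n^2}$ for some $\kappa=\kappa(\theta)>0$ and all large $n$. Our argument does not determine the exponent when $h$ is a fixed positive power of $n$.
\end{remark}

\section{Sign matrices with integer spectrum}\label{sec:integral}

Acyclic digraphs give many $0$-$1$ matrices with integer eigenvalues; see \cite{MORSWW}. A sign matrix cannot have a triangle of zeros, but it can have one after a common row has been subtracted from all its rows. If the row sums agree, this subtraction changes at most one eigenvalue.

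\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Let $v=(1,-1,1,\ldots)^T\in\{\pm1\}^n$ and $s=v^T\one$. Thus $s=0$ for even $n$ and $s=1$ for odd $n$. Consider the sign matrices $M$ whose $i$th row, for every $i$, is $(v_1,\ldots,v_i)$ followed by a rearrangement of $(v_{i+1},\ldots,v_n)$. For $i\leq n-2$, require in addition that this rearrangement begin with $-v_{i+1}$.

The matrix $D=M-\one v^T$ is strictly upper triangular, and $D\one=0$. Hence $M\one=s\one$, and $M$ induces the same nilpotent map as $D$ on $\R^n/\R\one$. It follows that
\[
        \det(zI-M)=z^{n-1}(z-s).
\]

If $u=n-i\geq2$, the number of choices for row $i$ is
\[
        \frac{\lfloor u/2\rfloor}{u}\binom{u}{\lfloor u/2\rfloor}\geq\frac{2^u}{6\sqrt u}.
\]
For $u=1$ there is one choice, so the same lower bound holds. Multiplying over the rows gives at least $6^{1-n}2^{\binom n2}/\sqrt{(n-1)!}$ matrices.

Now conjugate these matrices by the $(n-1)!$ permutations that fix the index $n$. We claim that the results are all distinct. The last row of $M$ is $v^T$. So, given a conjugate of $M$, subtracting its last row from every row recovers the corresponding conjugate of $D$. The nonzero entries of $D$ on the first $n-1$ indices form an acyclic digraph containing the path $1\to2\to\cdots\to n-1$. An acyclic digraph has at most one directed path through all its vertices. We therefore recover the permutation, and then $M$.

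Thus at least $6^{1-n}\sqrt{(n-1)!}\;2^{\binom n2}$ sign matrices have characteristic polynomial $z^{n-1}(z-s)$. Division by $2^{n^2}$ gives the stated probability bound.
\end{proof}

\begin{remark}
Theorem~\ref{thm:integral} shows that the constant $1$ in Vu's conjectured exponent cannot be replaced by any constant larger than $1/2$. We do not prove a matching upper bound on the probability.
\end{remark}

\end{document}
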